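\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}
\newtheorem{definition}[thm]{Definition}
\newcommand{\bF}{\mathbb F}\newcommand{\bZ}{\mathbb Z}\newcommand{\bA}{\mathbb A}\newcommand{\bG}{\mathbb G}
\newcommand{\mO}{\mathcal O}\newcommand{\mE}{\mathcal E}\newcommand{\mF}{\mathcal F}\newcommand{\mV}{\mathcal V}\newcommand{\mR}{\mathcal R}\newcommand{\mL}{\mathcal L}\newcommand{\mX}{\mathcal X}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Selmer groups and genus one models in small characteristic]{On the average size of Selmer groups and genus one models in small characteristic}
\author{Claude}
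\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field. We prove that for $n=2,3,4,5$ the $n$-Selmer groups of the elliptic curves over $K$, ordered by height, have average size $3,4,7,6$ respectively. Bhargava, Shankar and Wang have proved this when the characteristic does not divide $6n$. We settle all the remaining cases, including those in which the characteristic divides $n$. The main step is a classification of genus one models together with a marked point. It follows that over every global function field the average rank is at most $1.05$, and that a positive proportion of elliptic curves have rank $0$ and satisfy the Birch and Swinnerton-Dyer conjecture.
\end{abstract}
\maketitle

\section{Introduction}
Let $B$ be a smooth, projective, geometrically connected curve of genus $\gamma$ over a finite field $\bF_q$ of characteristic $p$, and let $K=\bF_q(B)$. For a place $v$ we write $K_v$, $\mO_v$, $k_v$ for the completion, its integers and its residue field, and $q_v=|k_v|$. An elliptic curve $E/K$ has \emph{height} $d$ if its minimal discriminant $\Delta_{\min}$ has degree $12d$. Its $n$-Selmer group is defined using flat cohomology:
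\[ \Sel_n(E)=\ker\Big(H^1(K,E[n])\to\prod_v H^1(K_v,E)\Big). \]
This finite group contains $E(K)/nE(K)$, so its size bounds the rank of $E$.

\begin{prob}
Find the average of $|\Sel_n(E)|$ when the elliptic curves $E/K$ are ordered by height.
\end{prob}

The expected answer, over any global field, comes from work of de Jong \cite{dJ}, Poonen and Rains \cite{PR}, and Bhargava and Shankar \cite{BS4}. We quote it in the form of \cite[Conjecture A]{Ach}.

\begin{conj}\label{conj}
The average size of $\Sel_n(E)$ is $\sigma(n)$, the sum of the divisors of $n$.
\end{conj}

Over $\mathbb Q$ this was proved for $n\le5$ in \cite{BS2,BS3,BS4,BS5}. Over function fields, bounds which tend to $\sigma(n)$ as $q\to\infty$ were obtained by de Jong \cite{dJ} for $n=3$ and $K=\bF_q(t)$, and by H\`o, L\^e H\`ung and Ng\^o \cite{HLN} for $n=2$ and $p\ge5$. Landesman \cite{La} treated general $n$ when the limit $q\to\infty$ is taken first. Recently Bhargava, Shankar and Wang \cite[\S5]{BSW} proved the conjecture for $n\le5$ over all global fields of characteristic not dividing $6n$. In arbitrary characteristic, Achenjang \cite{Ach} proved the upper bound $1+2\zeta(2)\zeta(10)$ for $n=2$, where $\zeta$ is the zeta function of $B$.

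Thus, for $n\le 5$, the cases $p=2$, $p=3$ and $p=n=5$ were left open. To our knowledge, the exact average was not known for any field whose characteristic divides $n$. We prove:

\begin{theorem*}
Conjecture \ref{conj} holds for $n=2,3,4,5$ over every global function field.
\end{theorem*}

Selmer elements are orbits of \emph{genus one models}, such as binary quartic forms when $n=2$. The usual method computes the local density of soluble models by changing variables from a model to a group element and the invariants. If $p\mid n$, this change of variables is inseparable and $E(K_v)/nE(K_v)$ is infinite. If $p\le3$, the invariants do not even determine the Jacobian.

Our way around this has a finite field analogue in the work of Kaipa and Pradhan \cite{KP} on lines of $PG(3,q)$ in characteristic $3$. They show that the binary quartics over $\bF_q$ with a given nonzero $\jmath$-invariant form $i$ orbits with stabilizers of order $i$, where $i\in\{1,2,4\}$. So each such $\jmath$-invariant has mass one. They also identify the curve attached to a quartic with a fixed elliptic curve, by moving a rational point to a standard position and applying a transformation of Mordell. We carry out a similar normalisation in families, keeping track of the point, and obtain:

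\medskip
\emph{Up to equivalence, a genus one model with a marked point is the same as an elliptic curve with a differential and a marked point. This correspondence preserves volumes in every characteristic.}
\medskip

Integrating over the marked point gives the mass-one property over each $K_v$. The global count then follows the vector bundle method of \cite{dJ,HLN}.

\subsection{Statement of results}
For each $v$ let $\Sigma_v$ be a non-empty set of isomorphism classes of elliptic curves over $K_v$, whose equations form an open and closed subset of the nonsingular Weierstrass equations. We call $\Sigma=(\Sigma_v)$ a \emph{large family} if, for almost all $v$, the set $\Sigma_v$ contains every curve with $v(\Delta_{\min})\le1$. Let $\mu_v>0$ be the measure in $\mO_v^5$ of the minimal Weierstrass equations of curves in $\Sigma_v$. Let $\Sigma(d)$ be the set of isomorphism classes of curves $E/K$ of height $d$ that lie in every $\Sigma_v$. Put $h_B=|\Pic^0(B)|$ and
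\[ c_\Sigma=\frac{h_B\,q^{2-2\gamma}}{q-1}\prod_v\mu_v . \]
The product is positive, since $\mu_v=1-O(q_v^{-2})$.

\begin{thm}\label{main}
Let $\Sigma$ be a large family and let $2\le n\le5$. As $d\to\infty$,
\[ |\Sigma(d)|\sim 2c_\Sigma\,q^{10d},\qquad \frac1{|\Sigma(d)|}\sum_{E\in\Sigma(d)}|\Sel_n(E)|\longrightarrow\sigma(n). \]
\end{thm}

For the family of all curves, the first asymptotic is known with weights $1/|\Aut E|$ by \cite{Ach}. The averages over height at most $d$ follow by summation.

\begin{thm}\label{ranks}
Order all elliptic curves over $K$ by height.
\begin{enumerate}
\item The upper limit of the average rank is at most $21/20$. The curves of rank at most $1$ have lower density at least $19/24$.
\item A positive proportion of the curves have rank $0$, have finite Tate--Shafarevich group, and satisfy the Birch and Swinnerton-Dyer conjecture.
\end{enumerate}
\end{thm}

For comparison, the bound on the average rank in \cite{Ach} is $\frac12+\zeta(2)\zeta(10)$, which exceeds $3/2$. We prove nothing about $n\ge6$.

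In \S\ref{setup} we collect the facts we need about genus one models. Pointed models are classified in \S\ref{pointed}, and the local masses are computed in \S\ref{local}. In \S\ref{bundles} we pass to vector bundles and show that the very unstable ones are negligible. The other bundles are handled by a sieve in \S\ref{sieve}. The two theorems are proved in \S\ref{proofs}.

\section{Geometric setup}\label{setup}
Let $V$ be the affine space over $\bZ$ of genus one models $\varphi$ of degree $n$, as in \cite[\S3]{Fi1}. These are:
\begin{description}
\item[$n=1$] Weierstrass equations, with coefficients $a_1,a_2,a_3,a_4,a_6$;
\item[$n=2$] equations $x_3^2+h(x_1,x_2)x_3=f(x_1,x_2)$, with $h,f$ forms of degrees $2,4$;
\item[$n=3$] cubic forms in $x_1,x_2,x_3$;
\item[$n=4$] pairs of quadratic forms in $x_1,\dots,x_4$;
\item[$n=5$] alternating $5\times5$ matrices $(\varphi_{ij})$ of linear forms in $x_1,\dots,x_5$.
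\end{description}
A model defines a scheme $C_\varphi$ with a line bundle $L_\varphi$, which is $\mO(1)$ for $n\geq2$ and is given by the origin for $n=1$. For $n=5$ the equations of $C_\varphi$ are the $4\times4$ Pfaffians. We write $P_i$ for the Pfaffian omitting row and column $i$.

Put $s=1,1,1,2,5$ for $n=1,\dots,5$. For $n\ge2$, an element $(g_1,g_2)\in GL_s\times GL_n$ acts on $V$ as follows. The matrix $g_2$ substitutes the variables. The matrix $g_1$ acts by $(h,f)\mapsto(g_1h,g_1^2f)$ if $n=2$, by $\varphi\mapsto g_1\varphi$ if $n=3,4$, and by $\varphi\mapsto g_1\varphi g_1^T$ if $n=5$. Let $G_0$ be the quotient by the central $\bG_m$ that acts trivially. It has the character
\[ \chi=\det g_1\det g_2\quad(n\le4),\qquad \chi=(\det g_1)^2\det g_2\quad(n=5). \]
For $n=1$, let $G_0=\bG_m$ act by $a_i\mapsto t^ia_i$, with $\chi(t)=t$. By \emph{scalars} we mean this group if $n=1$, the maps $(h,f)\mapsto(th,t^2f)$ if $n=2$, and the maps $\varphi\mapsto t\varphi$ if $n\ge3$.

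Let $R$ be the group of unipotent changes of Weierstrass coordinates if $n=1$, and the group of substitutions $x_3\mapsto x_3+r(x_1,x_2)$ if $n=2$. For $n\geq 3$ let $R$ be trivial. Put $G=R\rtimes G_0$ and $G^1=\ker\chi$. The group $G^1$ is smooth and unimodular, and
\[ \dim V-\dim R=s^2+n^2,\qquad \dim G^1=\dim V-2. \]
Put $\varrho=6,3,0,0,0$ for $n=1,\dots,5$. An element $g\in G$ has Jacobian determinant $\chi(g)^{10+\varrho}$ on $V$, and acts on $\mathrm{Lie}\,G^1$ with determinant $\chi(g)^\varrho$.

\begin{prop}[\cite{Fi1,CFS,Fi2}]\label{known}
There is a polynomial $\Delta\in\bZ[V]$, with $\Delta(g\varphi)=\chi(g)^{12}\Delta(\varphi)$, which has the following properties in every characteristic.
\begin{enumerate}
\item $C_\varphi$ is a smooth curve of genus one if and only if $\Delta(\varphi)\ne0$. Its Jacobian $E_\varphi$ then has a Weierstrass equation of discriminant $\Delta(\varphi)$ whose coefficients are fixed polynomials in $\bZ[V]$.
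\item Over an algebraically closed field $\Delta$ is irreducible. The locus $Z_0$ where $C_\varphi$ is not an integral curve is closed, of codimension at least $2$.
\item Where $C_\varphi$ is a curve, it varies in a flat family and carries a generator $\eta_\varphi$ of its dualizing sheaf, with $g^*\eta_{g\varphi}=\chi(g)^{-1}\eta_\varphi$. If $\Delta(\varphi)\neq0$, the pair $(C_\varphi,\eta_\varphi)$ has discriminant $\pm\Delta(\varphi)$.
\item If $\varphi\in V(K_v)$ is nonsingular and $C_\varphi(K_v)\ne\emptyset$, then some $g\varphi$ with $g\in G(K_v)$ is integral and has $v(\Delta(g\varphi))=v(\Delta_{\min}(E_\varphi))$.
\end{enumerate}
\end{prop}

Part (1) is \cite[Theorem 4.4]{Fi1}, \cite[Theorem 2.10]{CFS} and \cite[Theorem 1.1]{Fi2}. Part (4) is the minimisation theorem of \cite[\S3]{CFS} and \cite[Theorem 2.1]{Fi2}. For (2), the zero set of $\Delta$ is irreducible by \cite[Proposition 4.5]{Fi1}. On the Weierstrass models of \cite[Proposition 4.7]{Fi1}, $\Delta$ restricts to the usual discriminant, which is not a proper power. These models include an integral nodal curve, so $Z_0$ is a proper closed subset of $\{\Delta=0\}$. In (3), $\eta_\varphi$ is given over $\bZ$ by the Koszul resolution, or by the Pfaffian resolution \cite{BE} when $n=5$. The stated identities need only be checked in characteristic $0$, where they are in \cite[\S5.4]{Fi1}.

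\begin{lem}\label{orbits}
Let $F$ be a field. Every smooth genus one curve over $F$ with a line bundle of degree $n$ is isomorphic to some $(C_\varphi,L_\varphi)$. Every isomorphism $C_\varphi\to C_{\varphi'}$ matching the classes of $L_\varphi$ and $L_{\varphi'}$ is induced by a unique $g\in G(F)$ with $g\varphi=\varphi'$. The uniqueness holds over any local ring in which $\Delta(\varphi)$ is a unit.
\end{lem}
\begin{proof}
For $n\le4$ the existence statements follow from the Riemann--Roch theorem. For $n=5$ a model exists by the Buchsbaum--Eisenbud theorem \cite{BE}, which holds over any field. Given an isomorphism, we may apply an element of $G(F)$ and assume that $\varphi$ and $\varphi'$ have proportional vectors of Pfaffians. Both matrices then present the ideal $I$ of the curve, so $\varphi'=\varphi T$ with $T\in GL_5(F)$. As both are alternating, $T^T\varphi=\varphi T$. Hence $T^T$ induces an endomorphism of $I$ of degree $0$. Such an endomorphism is a scalar, so $T$ is a scalar.

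Now suppose that $g$ fixes $\varphi$ and acts trivially on $C_\varphi$. If $n\ge2$, then $g_2$ is a scalar matrix, because the variables form a basis of $H^0(L_\varphi)$. For $n\geq3$ the equations are linearly independent, so $g_1$ is a scalar matrix too, and $g\varphi=\varphi$ gives $g=1$. For $n\le2$ the action on the remaining coordinate functions gives $g=1$.
\end{proof}

\begin{definition}
A model $\varphi$ over a discrete valuation ring is \emph{good} if $v(\Delta(\varphi))\le1$ and its reduction is not in $Z_0$.
\end{definition}

\begin{lem}\label{good}
Let $\mO$ be a discrete valuation ring with fraction field $F$.
\begin{enumerate}
\item If $\varphi$ is good, then $v(\Delta(\varphi))=v(\Delta_{\min}(E_\varphi))$. If moreover $F=K_v$, then $C_\varphi(F)\neq\emptyset$.
\item If $g\in G(F)$ and both $\varphi$ and $g\varphi$ are good, then $g\in G(\mO)$.
\item On the locus $\Delta\ne0$, the morphism $(g,\varphi)\mapsto(g\varphi,\varphi)$ is proper.
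\end{enumerate}
\end{lem}
\begin{proof}
The valuation assertion in (1) follows from Proposition \ref{known}(1). A geometrically integral curve of arithmetic genus one over a finite field has a smooth rational point, and this point lifts by Hensel's lemma.

For (2) we may assume that $\mO$ is strictly henselian. The $\mO$-scheme defined by $\varphi$ is flat, has geometrically integral fibres, and has a section through its smooth locus. So it is a Weierstrass model. By Proposition \ref{known}(3) its discriminant has valuation at most $1$, so it is the minimal regular model of $C_\varphi$. The same holds for $g\varphi$, and therefore $g$ extends to an isomorphism of the two $\mO$-schemes. This settles $n=1$. For $n\ge2$, the isomorphism preserves $\mO(1)$, since the special fibres are integral. The variables are an $\mO$-basis of $H^0(\mO(1))$, so $g_2\in F^\times GL_n(\mO)$.

For $n\ge3$ the equations are an $\mO$-basis of the lowest degree part of the ideal, so $g_1\in F^\times GL_s(\mO)$. For $n=2$, the section $x_3$ completes the quadratic monomials to a basis of $H^0(\mO(2))$. In each case $g$ is a scalar times an element of $G(\mO)$. The scalar is a unit, because $\chi(g)$ is a unit.

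Part (3) follows from (2) by the valuative criterion.
\end{proof}

Call a pair $(C,L)$ over $F$, or a model of it, \emph{primitive} if $L$ is not divisible in $\Pic_{C/F}(F)$ by any prime factor of $n$.

\begin{lem}\label{finite}
There is $c>0$ such that, if $q_v$ is large, at least $c\,|V(k_v)|$ models over $k_v$ are nonsingular and primitive.
\end{lem}
\begin{proof}
For $n=1$ this is clear. Otherwise let $\ell$ be the prime dividing $n$. Over $k_v$ every genus one curve has a point, and $E(k_v)/nE(k_v)$ has the same order as $E(k_v)[n]$. By Lemma \ref{orbits} the number of models in question is therefore
\[ |G(k_v)|\sum_{E/k_v}\frac{1}{|\Aut E|}\Big(1-\frac1{|E(k_v)/\ell E(k_v)|}\Big). \]
The point $(0,0)$ has order $2,3,5$ respectively on the curves
\[ y^2+xy=x^3+tx,\qquad y^2+xy+ty=x^3,\qquad y^2+(1-t)xy-ty=x^3-tx^2. \]
In each family $\jmath$ has a pole at $t=0$, so it is non-constant. Hence the sum is $\gg q_v$. Since $\dim V=\dim G+1$, the lemma follows.
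\end{proof}

For $n=2$ and $p=3$, the primitive models are the quartics without a rational root, whose orbits are listed in \cite{KP}.

\section{Orbits of pointed models}\label{pointed}
Let $Y$ be the $\bZ$-scheme of pairs $(\varphi,Q)$, where $C_\varphi$ is a curve and $Q$ is a smooth point of it. The form $d\varphi\wedge\eta_\varphi$ of top degree on $Y$ is $G^1$-invariant.

To a pair with $\Delta(\varphi)\ne0$ we attach an elliptic curve $E$, a differential $\eta=\eta_\varphi$ and a point $P$. If $n\ge2$, then $E$ is $C_\varphi$ with origin $Q$, and $P$ is defined by $L_\varphi\simeq\mO((n-1)Q+P)$. If $n=1$, then $E=C_\varphi$ and $P=Q$. Let $Y^\circ$ be the open set where $\Delta\ne0$ and $2P\ne0$. It omits only finitely many points of each nonsingular $C_\varphi$.

For $a=(a_1,a_2,a_3)$ put
\[ E_a:\ y^2+a_1xy+a_3y=x^3+a_2x^2,\qquad \eta_a=\frac{dx}{2y+a_1x+a_3},\qquad P_a=(0,-a_3). \]
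The discriminant of $E_a$ is $a_3^2\Delta_0$, where
\[ \Delta_0=-27a_3^2+(a_1^3+36a_1a_2)a_3-a_2(a_1^2+4a_2)^2 . \]
As a quadratic in $a_3$, this has discriminant $(a_1^2-12a_2)^3$. So $\Delta_0$ is irreducible in $\bZ[a]$. Let $A^\circ\subset\bA^3_\bZ$ be the open set $a_3\Delta_0\ne0$.

Over any local ring, a triple $(E,\eta,P)$ with $2P\neq0$ on the closed fibre is isomorphic to $(E_a,\eta_a,P_a)$ for a unique $a\in A^\circ$, by a unique isomorphism. Indeed, $\eta$ fixes the scaling of the Weierstrass coordinates. The remaining freedom is exactly used up by moving $-P$ to $(0,0)$ and making its tangent horizontal.

Let $O$ be the origin of $E_a$. For $n\ge2$, the first $n$ of the functions
\[ (x_1,\dots,x_5)=(1,\ y/x,\ x,\ y,\ x^2) \]
form a basis of $H^0(E_a,(n-1)O+P_a)$. They give the following models $\varphi_a$, versions of which appear in \cite{CFS,Fi2}:
\begin{align*}
n=2:&\quad x_3^2+(a_2x_1^2-a_1x_1x_2-x_2^2)x_3=a_3x_1^3x_2,\\
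n=3:&\quad x_1x_3^2+(a_2x_1^2-a_1x_1x_2-x_2^2)x_3-a_3x_1^2x_2,\\
n=4:&\quad \big(x_1x_4-x_2x_3,\ \ x_3^2+x_1(a_2x_3-a_1x_4)-x_2(x_4+a_3x_1)\big),\\
n=5:&\quad\begin{pmatrix}0&0&x_1&x_2&x_3\\ &0&x_3&x_4&x_5\\ &&0&0&x_4+a_3x_1\\ &&&0&x_5+a_2x_3-a_1x_4\\ &&&&0\end{pmatrix}.
\end{align*}
The origin of $E_a$ becomes $Q_a=(0:1:1)$ if $n=2$, and $Q_a=(0:\dots:0:1)$ if $n\ge3$. For \emph{every} $a\in\bA^3$, the scheme $C_{\varphi_a}$ is a curve and $Q_a$ is a smooth point of it. For $n=1$ we put $(\varphi_a,Q_a)=(E_a,P_a)$.

Let $n\ge2$. On the chart $x_1=1$, we eliminate $x_4=x_2x_3$ and $x_5=x_3^2$ when they occur. Each model then becomes the equation
\[ \Theta=x_3^2+(a_2-a_1x_2-x_2^2)x_3-a_3x_2=0, \]
and $\eta_{\varphi_a}=\pm dx_2/(\partial\Theta/\partial x_3)$. For $n=5$, note that $\varphi_{13}$ is a unit on this chart, so the Pfaffian complex reduces to the Koszul complex of $P_2,P_4,P_5$. Substituting $y=x_2x$ in the equation of $E_a$ gives $-x\Theta$, and taking residues shows that $\eta_{\varphi_a}=\pm\eta_a$. We fix the sign of $\eta$ so that $\eta_{\varphi_a}=\eta_a$.

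\begin{thm}\label{slice}
Let $dg$ be a generator of the invariant top forms on $G^1$ over $\bZ$. The morphism
\[ \Psi:G^1\times A^\circ\to Y^\circ,\qquad (g,a)\mapsto g(\varphi_a,Q_a), \]
is bijective on points over every field, and
\[ \Psi^*(d\varphi\wedge\eta)=\pm a_3\;dg\wedge da_1\wedge da_2\wedge da_3 . \]
\end{thm}
\begin{proof}
The triple attached to a point of $Y^\circ(F)$ is isomorphic to a unique $(E_a,\eta_a,P_a)$. By Lemma \ref{orbits} the isomorphism comes from an element of $G(F)$. This element lies in $G^1$ because it preserves the differential. So $\Psi$ is surjective.

Now work over a local ring, and suppose $g(\varphi_a,Q_a)=(\varphi_{a'},Q_{a'})$ with $g\in G^1$. Then $g$ induces an isomorphism of the two triples. Hence $a=a'$ and $g$ acts trivially on the curve, so $g=1$ by Lemma \ref{orbits}. Applying this to $F$ and to $F[\epsilon]/(\epsilon^2)$ shows that $\Psi$ is injective on points and on tangent vectors. The source and target are smooth of the same dimension, so $\Psi$ is \'etale in every characteristic.

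By invariance, $\Psi^*(d\varphi\wedge\eta)=J(a)\,dg\wedge da$, and $J$ is a unit on $A^\circ$. Thus $J=\pm a_3^i\Delta_0^j$. We have $i,j\ge0$, because $J$ is regular on all of $\bA^3$. For $n\ge2$ this holds since $(\varphi_a,Q_a)\in Y$ for every $a$. For $n=1$ it holds since, on eliminating $a_6$, the form becomes $\pm da_1\wedge\dots\wedge da_4\wedge dx\wedge dy$.

Put $t\cdot a=(ta_1,t^2a_2,t^3a_3)$. The models $\varphi_a$ are weighted homogeneous when $x_k$ has weight $k-1$. So there is a diagonal one-parameter subgroup $g_t$ with $g_t(\varphi_a,Q_a)=(\varphi_{t\cdot a},Q_{t\cdot a})$, and comparing discriminants gives $\chi(g_t)=t$. We have
\[ \Psi(g_tgg_t^{-1},t\cdot a)=g_t\Psi(g,a). \]
On the left, $dg\wedge da$ is multiplied by $t^{\varrho+6}$. On the right, $d\varphi\wedge\eta$ is multiplied by $t^{\varrho+9}$. Hence $J$ has weight $3$. Therefore $3i+6j=3$, which forces $(i,j)=(1,0)$.
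\end{proof}

\section{Local masses}\label{local}
Fix a large family $\Sigma$ and a place $v$. Write $F=K_v$ and $\mO=\mO_v$, and normalise the additive Haar measure so that $\mO$ has measure $1$. The measure $|dg|$ gives $G^1(\mO)$ the volume
\[ \nu_v=\frac{|G^1(k_v)|}{q_v^{\dim G^1}}=\prod_{i=2}^s(1-q_v^{-i})\prod_{i=2}^n(1-q_v^{-i}). \]

Call $\varphi\in V(F)$ \emph{allowed} if it is nonsingular, $C_\varphi(F)\ne\emptyset$ and $E_\varphi\in\Sigma_v$. The allowed models are open and closed in the nonsingular locus, and $v(\Delta_{\min}(E_\varphi))$ is locally constant on them.

A \emph{frame} of an allowed model $\varphi$ is a coset $G(\mO)g$ such that $g\varphi$ is integral and $v(\Delta(g\varphi))=v(\Delta_{\min}(E_\varphi))$. Frames exist by Proposition \ref{known}(4). Integral models with a given finite value of $v(\Delta)$ form a compact set. So by Lemma \ref{good}(3), the set of frames is finite and locally constant in $\varphi$.

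By Lemma \ref{good}(2), at most one frame makes $\varphi$ good. If there is such a frame, let $\mX(\varphi)$ consist of that frame alone. Otherwise let $\mX(\varphi)$ be the set of all frames. Following the weighting method of \cite{BS2}, we put
\[ w_v(\varphi)=\begin{cases}1/|\mX(\varphi)|&\text{if $\varphi$ is allowed and }G(\mO)\in\mX(\varphi),\\0&\text{otherwise.}\end{cases} \]
The function $w_v$ is $G(\mO)$-invariant, supported on $V(\mO)$, bounded by $1$, and locally constant away from $\Delta=0$. For almost all $v$ it equals $1$ on all good models. For every allowed $\varphi$,
\begin{equation}\label{sumone}
\sum_{g\in G(\mO)\backslash G(F)}w_v(g\varphi)=1 .
\end{equation}

\begin{prop}\label{mass}
For $1\le n\le5$ we have $\int_{V(\mO)}w_v\,|d\varphi|=\nu_v\mu_v$.
\end{prop}
\begin{proof}
Let $\vol(\varphi)=\int_{C_\varphi(F)}|\eta_\varphi|$. It is $G^1(F)$-invariant, and positive when $\varphi$ is allowed. Also $\vol(\varphi_a)=\vol(E_a)$, which does not depend on $n$. By Fubini's theorem and Theorem \ref{slice},
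\[ \int w_v\,|d\varphi|=\int_{Y^\circ(F)}\frac{w_v(\varphi)}{\vol(\varphi)}\,|d\varphi\wedge\eta|
=\int_{A^\circ(F)}\frac{|a_3|}{\vol(E_a)}\int_{G^1(F)}w_v(g\varphi_a)\,|dg|\,|da| . \]
Let $\Omega$ be the set of $a$ such that $E_a\in\Sigma_v$ and $v(a_3^2\Delta_0)=v(\Delta_{\min}(E_a))$. For $a\notin\Omega$ the inner integral vanishes.

For $a\in\Omega$, every frame $G(\mO)g$ of $\varphi_a$ has $\chi(g)\in\mO^\times=\chi(G(\mO))$. So it contains exactly one coset of $G^1(\mO)$ in $G^1(F)$, and the inner integral equals $\nu_v$ by \eqref{sumone}. Thus
\[ \int w_v\,|d\varphi|=\nu_v\int_\Omega\frac{|a_3|}{\vol(E_a)}\,|da| . \]
The last integral is independent of $n$, so we may evaluate it with $n=1$. In that case $\nu_v=1$, and $w_v$ is the indicator function of the minimal equations of curves in $\Sigma_v$. The integral is therefore $\mu_v$.
\end{proof}

\section{Selmer elements and vector bundles}\label{bundles}
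\subsection{The counting formula}
An element of $\Sel_n(E)$ is a pair $(C,L)$, where $C$ is an everywhere locally soluble $E$-torsor and $L\in\Pic^n_{C/K}(K)$. The class $L$ is represented by a line bundle, by the Hasse principle for the Brauer group of $K$. The automorphism group of such an element is $E(K)[n]$.

Let $s_n(E)$ be the number of primitive elements. Then $s_1=1$, and $s_n=|\Sel_n|-1$ for $n=2,3,5$. For $n=4$, the imprimitive elements form the image of $\Sel_2(E)$. Put
\[ N_n(d)=\sum_{E\in\Sigma(d)}\frac{s_n(E)}{|\Aut E|\,|E(K)[n]|}. \]
By Lemma \ref{orbits}, this counts the $G(K)$-orbits of primitive, everywhere allowed models with Jacobian of height $d$. Each orbit is weighted by the inverse of the order of its stabilizer.

Let $\bA_K$ be the ring of adeles and $\hat\mO=\prod\mO_v$, and put $w=\prod w_v$. For $g\in G(\bA_K)$ define
\begin{gather*}
d(g)=\sum_v v(\chi(g_v))\deg v,\qquad \Gamma_g=G(K)\cap g^{-1}G(\hat\mO)g,\\
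H(g)=\{\varphi\in V(K):g\varphi\in V(\hat\mO)\}.
\end{gather*}
If $w(g\varphi)\ne0$, then $E_\varphi$ has height $d(g)$ by the product formula. So \eqref{sumone} gives
\begin{equation}\label{unfold}
N_n(d)=\sum_{\substack{g\in G(\hat\mO)\backslash G(\bA_K)/G(K)\\ d(g)=d}}\frac1{|\Gamma_g|}\sum_{\substack{\varphi\in H(g)\\ \text{primitive}}}w(g\varphi).
\end{equation}

The double cosets of $G_0$ are the $G_0$-bundles on $B$. For $n\geq2$, such a bundle is a pair $(\mF,\mE)$ of vector bundles of ranks $s$ and $n$, up to the twisting by line bundles given by the central $\bG_m$. We call $d(g)$ its degree. The \emph{mass} of a set of bundles is the sum of the numbers $1/|\Aut|$.

By Siegel's formula (see \cite{HN}), the vector bundles of rank $r$ and any fixed degree have mass $\frac{h_B}{q-1}q^{(r^2-1)(\gamma-1)}\zeta(2)\cdots\zeta(r)$. For given $d$ there are exactly $n$ pairs $(\deg\mF,\deg\mE)$ up to twisting. Hence, for $1\le n\le 5$, the $G_0$-bundles of degree $d$ have mass
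\begin{equation}\label{siegel}
M=\frac{n\,h_B}{q-1}\,q^{(s^2+n^2-2)(\gamma-1)}\prod_v\nu_v^{-1}.
\end{equation}

Let $\mV$ and $\mR$ be the vector bundles attached to a $G_0$-bundle through $V$ and $\mathrm{Lie}\,R$. They have degrees $(10+\varrho)d$ and $\varrho d$. The double cosets $g$ of $G$ lying above this bundle come from torsors under the twisted form of $R$. They satisfy
\begin{equation}\label{unip}
\sum_g\frac1{|\Gamma_g|}=\frac{q^{h^1(\mR)-h^0(\mR)}}{|\Aut|},\qquad |H(g)|\le q^{h^0(\mV)} .
\end{equation}
If $h^1(\mR)=0$, there is only one such double coset. It has a representative $g\in G_0(\bA_K)$, and then $H(g)=H^0(\mV)$.

\subsection{Vanishing coefficients}
In this subsection $n\ge3$. We label the coefficients of a model as follows.
\begin{description}
\item[$n=3$] $(ijk)$ is the coefficient of $x_ix_jx_k$.
\item[$n=4$] $(r;ij)$ is the coefficient of $x_ix_j$ in the $r$-th quadric.
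\item[$n=5$] $(ij;k)$ is the coefficient of $x_k$ in $\varphi_{ij}$.
\end{description}
Write $c'\preceq c$ if $c'$ is obtained from $c$ by lowering indices. We say that $\varphi$ \emph{vanishes on} a set of labels if its coefficient $c'$ is zero whenever $c'\preceq c$ for some $c$ in the set. Lists like the next one, in characteristic $0$, go back to \cite{BS3,BS4,BS5}.

\begin{lem}\label{patterns}
A model over any field that vanishes on one of the following \emph{excluded sets} is singular or imprimitive.
\begin{description}
\item[$n=3$] $\{(113)\}$ and $\{(122)\}$.
\item[$n=4$] $\{(1;14)\}$, $\{(1;23)\}$, $\{(2;13)\}$ and $\{(2;22)\}$.
\item[$n=5$] The sets of the following four kinds.
\begin{enumerate}
\item[(a)] Each single label among $(45;1)$, $(25;2)$, $(34;2)$, $(15;3)$, $(24;3)$, $(14;4)$, $(23;4)$, $(13;5)$.
\item[(b)] $\{(12;5),(25;1)\}$ and $\{(12;5),(15;2),(24;2)\}$.
\item[(c)] $\{(35;1),(23;3)\}$ and $\{(35;1),(13;4)\}$.
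\item[(d)] $\{(25;1),(34;1),(15;2),(24;2),(14;3),(23;3),(13;4)\}$.
\end{enumerate}
\end{description}
\end{lem}
\begin{proof}
Let $Q=(1:0:\dots:0)$ and $C=C_\varphi$.

Let $n=3$. In the first case $C$ is singular at $Q$. In the second, either $C$ contains the line $x_3=0$, or this line cuts out $3Q$.

Let $n=4$. In the first two cases the first quadric is a cone. If $C$ is nonsingular, it is a double cover of the base conic, which must be smooth. The pull-back of the degree one class of the conic is then a rational class $L'$ with $2L'=L_\varphi$. In the third case $C$ is singular at $Q$, and in the fourth it contains the line $x_3=x_4=0$.

Let $n=5$. Write $\ell$ for the line $x_3=x_4=x_5=0$ and $\Pi$ for the plane $x_4=x_5=0$. Recall that $C$ is the locus where $\varphi$ has rank at most $2$.

(a) For $(45;1)$, all the Pfaffians are singular at $Q$. For $(25;2)$ and $(34;2)$, the curve contains $\ell$. For $(15;3)$, it contains the conic $P_1=0$ of $\Pi$. For $(24;3)$, it contains the line $\varphi_{34}=0$ of $\Pi$. For the last three labels, $P_5=\pm(\varphi_{12}\varphi_{34}-\varphi_{13}\varphi_{24}+\varphi_{14}\varphi_{23})$ is reducible or zero. None of these can happen for a nonsingular model.

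(b) Here $\varphi_{12}=0$, and the first two rows vanish at some point. In the first case this point is $Q$. In the second it is a zero of $\varphi_{25}$ on $\ell$. The point lies on $C$, and $P_3,P_4,P_5$ vanish there to order two. So it is a singular point.

(c) At $Q$ only the entry $\varphi_{45}$ can be nonzero. The linear parts of the Pfaffians at $Q$ are therefore multiples of $\varphi_{12},\varphi_{13},\varphi_{23}$. These three forms are dependent, so $Q$ is a singular point of $C$.

(d) By (a), we may assume that the coefficients $(14;4)$, $(23;4)$, $(15;3)$, $(24;3)$, $(25;2)$, $(34;2)$ are nonzero. Then $P_5$ restricts to a nonzero multiple of $x_4^2$ on $x_5=0$. Similarly $P_3$ restricts to a nonzero multiple of $x_3^2$ on $\Pi$, and $P_1$ to a nonzero multiple of $x_2^2$ on $\ell$. Thus the hyperplane $x_5=0$ meets $C$ only at $Q$, and $L_\varphi\simeq\mO(5Q)$.
\end{proof}

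Let $\lambda=(e_1,\dots,e_n;u_1,\dots,u_s)$ be a real vector with $\sum e_k=\sum u_i=0$. Its \emph{roots} are $\alpha_{kl}=e_k-e_l$ for $k<l$ and $\beta_{ij}=u_i-u_j$ for $i<j$. Let $\rho(\lambda)$ be the sum of all the roots, and call $\lambda$ \emph{dominant} if they are all non-negative. For $d\ge0$ define the \emph{depth} of a label by
\begin{gather*}
\delta(ijk)=e_i+e_j+e_k-d,\qquad \delta(r;ij)=u_r+e_i+e_j-d/2,\\
\delta(ij;k)=u_i+u_j+e_k-d/5 .
\end{gather*}
Put $\delta^+=\max(\delta,0)$. If $\lambda$ is dominant and $c'\preceq c$, then $\delta(c')\ge\delta(c)$. Call $(\lambda,d)$ \emph{admissible} if $\lambda$ is dominant and each excluded set contains a label of depth at most $0$.

\begin{lem}\label{ineq}
There is $\kappa>0$ such that every admissible pair satisfies
\[ \Phi(\lambda,d):=\sum_c\delta^+(c)-\rho(\lambda)\le-\kappa|\lambda| . \]
\end{lem}
\begin{proof}
The admissible pairs form a closed cone, and $\Phi$ is continuous and homogeneous. Also $\Phi=-\rho(\lambda)$ when $d/|\lambda|$ is large. By compactness it suffices to show that $\Phi<0$ whenever $\lambda\ne0$.

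Changing a variable index $k$ to $l$ lowers the depth by $\alpha_{kl}$. Changing a quadric or matrix index $i$ to $j$ lowers it by $\beta_{ij}$. If such a change takes $c$ to a label of depth at most $0$, then $\delta^+(c)$ is at most that root, and we say that the root \emph{covers} $c$. We shall cover all the labels that can have positive depth by distinct roots.

\emph{The case $n=3$.} Only $(111)$ and $(112)$ can have positive depth. The first is covered by $\alpha_{13}$, and the second by either $\alpha_{12}$ or $\alpha_{23}$. Hence $\Phi\le-\max(\alpha_{12},\alpha_{23})$.

\emph{The case $n=4$.} Only six labels can have positive depth. The labels $(1;11)$, $(1;12)$, $(2;11)$ are covered by $\alpha_{14},\alpha_{24},\alpha_{13}$ respectively. Each of the other three is covered by both of its neighbours in the sequence
\[ \alpha_{34},\ (1;13),\ \beta_{12},\ (1;22),\ \alpha_{23},\ (2;12),\ \alpha_{12}. \]
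Any one of these four roots can be left unused. Hence $\Phi\le-\max(\alpha_{12},\alpha_{23},\alpha_{34},\beta_{12})$.

\emph{The case $n=5$.} The eight labels in Lemma \ref{patterns}(a) have depth at most $0$. By parts (b) and (c) of that lemma, one of the following holds.
\begin{description}
\item[A] $(35;1)$ and $(12;5)$ have depth at most $0$.
\item[B] $\delta(35;1)>0$, and $(12;5),(23;3),(13;4)$ have depth at most $0$.
\item[C] $\delta(12;5)>0$, and $(25;1),(24;2)$ have depth at most $0$.
\item[D] $\delta(12;5)>0$, and $(25;1),(15;2)$ have depth at most $0$.
\end{description}
In each case, Table \ref{cover} lists every label that can have positive depth, in the row of a root that covers it. Case A has two such lists.

\begin{table}[ht]
\begin{tabular}{c|cc|ccc}
root&A&A$'$&B&C&D\\ \hline
$\alpha_{15}$&$12;1$&$12;1$&$12;1$&$13;1$&$13;1$\\
$\alpha_{25}$&$12;2$&$12;2$&$12;2$&$13;2$&$13;2$\\
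$\alpha_{35}$&$12;3$&$12;3$&$12;3$&$13;3$&$13;3$\\
$\alpha_{45}$&$12;4$&$12;4$&$12;4$&$13;4$&$13;4$\\
$\alpha_{14}$&$14;1$&$14;1$&$13;1$&$14;1$&$14;1$\\
$\alpha_{24}$&$14;2$&$14;2$&$13;2$&$14;2$&$23;2$\\
$\alpha_{13}$&$24;1$&$24;1$&$23;1$&$15;1$&$24;1$\\
$\beta_{15}$&$13;1$&$13;1$&$14;1$&$12;1$&$12;1$\\
$\beta_{25}$&$23;1$&$23;1$&$24;1$&$12;3$&$12;2$\\
$\beta_{35}$&$13;3$&$13;3$&$34;1$&$23;1$&$23;1$\\
$\beta_{14}$&$13;2$&$13;2$&$15;1$&$12;2$&$12;3$\\
$\beta_{24}$&$23;2$&$23;2$&$25;1$&$12;4$&$12;4$\\
$\beta_{13}$&$15;1$&$15;1$&$14;2$&$12;5$&$12;5$\\ \hline
$\alpha_{12}$&$25;1$&$34;1$&--&$24;1$&$34;1$\\
$\beta_{45}$&$34;1$&$14;3$&$14;3$&$34;1$&$14;2$\\
$\alpha_{34}$&$14;3$&$23;3$&$13;3$&$23;3$&$14;3$\\
$\beta_{34}$&$23;3$&$13;4$&$35;1$&$23;2$&$23;3$\\
$\beta_{12}$&$13;4$&$15;2$&$15;2$&$14;3$&$15;1$\\
$\alpha_{23}$&$15;2$&$24;2$&$23;2$&$15;2$&$24;2$\\
$\beta_{23}$&$24;2$&$25;1$&$24;2$&--&--
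\end{tabular}
\medskip
\caption{Roots covering the labels of degree $5$}\label{cover}
\end{table}

In case B the unused root is $\alpha_{12}=\delta(35;1)-\delta(35;2)>0$. In cases C and D it is $\beta_{23}=\delta(12;5)-\delta(13;5)>0$. So $\Phi<0$ in these three cases.

In case A we get $\Phi\le0$. If $\Phi=0$, then in both columns A and A$'$ every label has $\delta^+$ equal to its root. The last seven rows of these two columns form a single cycle. So the seven roots there, and the values of $\delta^+$ on the seven labels there, are all equal. These labels form the excluded set (d), so the common value is $0$. Finally $\alpha_{45}=\delta^+(12;4)=\delta^+(13;4)=0$, since $\beta_{23}=0$. Hence $\lambda=0$.
\end{proof}

\subsection{Unstable bundles}
Let $n\ge2$. By taking line subbundles of maximal degree successively, we get full flags in $\mE$ and $\mF$. Write the degrees of the graded pieces, starting from the quotient line bundle, as $\deg\mE/n-e_k$ and $\deg\mF/s-u_i$. Then $e_k-e_{k+1}\ge-2\gamma$ and $u_i-u_{i+1}\ge-2\gamma$. We fix one such pair of flags for each $G_0$-bundle, and call $\lambda=(e;u)$ the \emph{type} of the bundle.

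The bundles of degree $d$ and type $\lambda$ have mass $O(q^{-\rho(\lambda)})$. Indeed, their mass is at most that of the flagged bundles, which is given by Riemann--Roch applied to the extensions of the graded pieces. The types lie in a fixed lattice, within bounded distance of the dominant cone. So the bundles with $|\lambda|>T$ have mass tending to $0$ as $T\to\infty$, uniformly in $d$.

\begin{prop}\label{cusp}
There is $\kappa>0$ such that the $G_0$-bundles of type $\lambda$ contribute $O(q^{10d-\kappa|\lambda|})$ to \eqref{unfold}, uniformly in $d\geq0$ and $\lambda$.
\end{prop}
\begin{proof}
Take coordinates over $K$ adapted to the flags.

Suppose $n\ge3$. The bundle $\mV$ has a filtration by line bundles of degrees $-\delta(c)$, whose sum is $10d$. Hence
\[ h^0(\mV)\le10d+\sum_c\delta^+(c)+O(1). \]
Choose a dominant $\lambda^*$ at bounded distance from $\lambda$. Choose $d^*=d+O(1)$ so large that every label of positive depth for $(\lambda^*,d^*)$ has positive depth for $(\lambda,d)$. The labels of positive depth for $(\lambda^*,d^*)$ are closed under lowering indices. So they define a quotient of $\mV$ which is filtered by line bundles of negative degree, and these coefficients vanish for every section of $\mV$.

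By Lemma \ref{patterns}, the bundle contributes nothing unless $(\lambda^*,d^*)$ is admissible. In that case the total contribution is $O(q^{10d+\Phi(\lambda^*,d^*)})$, and Lemma \ref{ineq} applies.

Suppose $n=2$, and put $e=e_1-e_2$. The graded pieces of $\mR$ have degrees $d$ and $d\pm e$. Those of $\mV$ have these three degrees together with $2d$, $2d\pm e$ and $2d\pm2e$. If $e\le d+\gamma$, all these degrees are bounded below. Then \eqref{unip} bounds the contribution by $O(q^{10d-e})$.

Now let $e>d+\gamma$ and $\varphi=(h,f)\in H(g)$. Let $h_0$ and $f_0$ be the coefficients of $x_1^2$ and $x_1^4$. Since $g\varphi$ is integral, there are an idele $(t_v)$ with $\sum v(t_v)\deg v=d-e$ and an adele $(r_v)$ such that
\[ t_v(h_0+2r_v)\in\mO_v,\qquad t_v^2(f_0-h_0r_v-r_v^2)\in\mO_v\qquad\text{for all }v. \]
Hence $h_0^2+4f_0$ is a section of a line bundle of negative degree, so it is zero. If $p=2$, then $h_0=0$ and each $t_v^2\,df_0$ is regular. As $2(d-e)+2\gamma-2<0$, we get $df_0=0$, so $f_0\in K^2$.

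In every characteristic, then, $x_3^2+h_0x_3-f_0$ is the square of a linear polynomial over $K$. So if $\varphi$ is nonsingular, the fibre of $C_\varphi$ over $(1:0)$ is twice a rational point, and $\varphi$ is imprimitive.
\end{proof}

\section{A sieve for good models}\label{sieve}
Fix $g_0\in G_0(\bA_K)$ and a place $\infty$. Let $\tau$ be the scalar given by a uniformizer at $\infty$. Put $g_m=\tau^mg_0$ and $H_m=H(g_m)$, and let $\varphi$ be uniformly distributed in the finite vector space $H_m$. By Riemann--Roch, for each finite set $S$ of places, $g_m\varphi$ becomes equidistributed in $\prod_{v\in S}V(\mO_v)$ as $m\to\infty$.

The next proof uses the sieve of Ekedahl \cite{Ek} and Poonen's device of adding $p$-th powers \cite{Po}.

\begin{lem}\label{tail}
The upper limit as $m\to\infty$ of the probability that $g_m\varphi$ fails to be good at some $v\notin S$ tends to $0$ as $S$ increases.
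\end{lem}
\begin{proof}
Fix $\theta\in K\setminus K^p$ and write $z'=dz/d\theta$. Let $S_0$ be a finite set containing $\infty$, such that for $v\notin S_0$ we have $g_{0,v}\in G_0(\mO_v)$, $\theta\in\mO_v$ and $v(d\theta)=0$. Assume $S\supset S_0$, and put $\epsilon=1/(3p)$.

Goodness at $v$ depends only on $\varphi$ modulo $2v$. By Proposition \ref{known}(2), both $Z_0$ and the singular locus of $\{\Delta=0\}$ have codimension at least $2$. So the models that are not good have measure $O(q_v^{-2})$ in $V(\mO_v)$. If $m$ is large and $\deg v\le\epsilon m$, then $\varphi$ is exactly uniform modulo $2v$. These places therefore contribute $O(\sum_{v\notin S}q_v^{-2})$, which tends to $0$ as $S$ increases.

Call $v\notin S_0$ \emph{large} if $\deg v>\epsilon m$. Let $N=\dim V$. The space $H_m$ has bounded index in a product of Riemann--Roch spaces $\prod_{i=1}^N\mL(D+\kappa_im\infty)$. Here $D$ is a fixed divisor supported on $S_0$, and $\kappa_i\ge1$ is the weight of the scalars on the $i$-th coordinate. So it suffices to bound the probability for a uniform element $z=(z_1,\dots,z_N)$ of this product.

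If $z$ is not good at a large place $v$, then the reduction of
\[ (X_1,\dots,X_{2N})=(z_1',\dots,z_N',z_1,\dots,z_N) \]
lies in the closed set
\[ \{(y,z):z\in Z_0\}\cup\Big\{(y,z):\Delta(z)=\sum_iy_i\,\partial_i\Delta(z)=0\Big\}. \]
This set has codimension at least $2$, since $\Delta$ is geometrically irreducible.

Each $X_j$ has poles only in $S_0$, of total degree $O(m)$. Given $X_1,\dots,X_{j-1}$, it is uniform on a coset of an additive group containing $\{b^p:b\in\mL(D_m)\}$, for a divisor $D_m$ supported on $S_0$ of degree at least $\epsilon m$. For the derivatives this follows from $(\theta b^p)'=b^p$, and for the $z_i$ it follows from $(b^p)'=0$. By Riemann--Roch, $X_j$ takes any given value, or any given residue at a large place, with conditional probability $O(q^{-\epsilon m})$. In particular, a fixed nonzero polynomial over $\bF_q$ vanishes at $(X_1,\dots,X_j)$ with probability $O(q^{-\epsilon m})$.

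We claim that for any closed $Z\subset\bA^j_{\bF_q}$ of codimension at least $2$, the point $(X_1,\dots,X_j)$ reduces into $Z$ at some large place with probability $O(q^{-\epsilon m})$. For $j=1$ the set $Z$ is empty. For $j>1$, let $Z'\subset\bA^{j-1}$ consist of the points whose whole fibre lies in $Z$. It has codimension at least $2$, so by induction we may ignore reductions into $Z'$.

The projection of $Z$ to $\bA^{j-1}$ lies in a hypersurface $\{U=0\}$, and we may assume that $U(X_1,\dots,X_{j-1})\ne0$. This function has $O(m)$ zeros counted with degree, so it vanishes at only $O(1)$ large places. At each of them, only $O(1)$ residues of $X_j$ lead into $Z$. This proves the claim, and the case $j=2N$ finishes the proof.
\end{proof}

Call $E/K$ \emph{typical} if $\Aut E=\{\pm1\}$ and $E(K)$ has no nonzero torsion.

\begin{prop}\label{density}
As $m\to\infty$, the average of $w(g_m\varphi)$ over $H_m$ tends to $\prod_v\nu_v\mu_v$. The proportion of $\varphi\in H_m$ that are singular, imprimitive, or have atypical Jacobian tends to $0$.
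\end{prop}
\begin{proof}
Each $w_v$ is bounded and locally constant off a closed set of measure zero. By equidistribution and Proposition \ref{mass}, the average of $\prod_{v\in S}w_v$ tends to $\prod_{v\in S}\nu_v\mu_v$. For large $S$, this finite product equals $w$ on all models that are good outside $S$. Lemma \ref{tail} now gives the first assertion.

A nonsingular model with nonsingular primitive reduction at some place is primitive, since a division of $L_\varphi$ would specialise. By Lemma \ref{finite} and equidistribution at any $r$ places of large degree, the singular or imprimitive models have upper density at most $(1-c)^r$. Their density is therefore $0$.

Finally, outside a set of arbitrarily small upper density, we may assume that $g_m\varphi$ is good outside a fixed set $S$ and has bounded $v(\Delta)$ at the places of $S$. The height $d$ of $E_\varphi$ then tends to infinity with $m$. So $E_\varphi$ has a place of multiplicative reduction, its $\jmath$-invariant is non-constant, and $\Aut E_\varphi=\{\pm1\}$.

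By Shioda's formula \cite{Sh}, a nonzero point $P$ has canonical height $2d+2(P\cdot O)-\sum_v\mathrm{contr}_v(P)$, where $P\cdot O\ge0$. The terms $\mathrm{contr}_v$ vanish at irreducible fibres, and so vanish outside $S$. They are bounded on $S$. For large $m$ the height is positive, so $P$ is not a torsion point.
\end{proof}

\section{Average sizes and ranks}\label{proofs}
\subsection{Proof of Theorem \ref{main}}
Let $1\le n\le5$ and fix $T$. For $n=1$ we regard every bundle as having type $\lambda=0$.

The $G_0$-bundles with $|\lambda|\le T$ have finitely many projectivisations, and $\Pic(B)/\langle\infty\rangle$ is finite. So these bundles lie in finitely many sequences $(g_m)$ of the kind considered in \S\ref{sieve}. For large $d$ they satisfy $h^1(\mV)=h^1(\mR)=0$. By \eqref{unip}, Riemann--Roch and Proposition \ref{density}, each of them contributes
\[ \frac{q^{10d+(s^2+n^2)(1-\gamma)}}{|\Aut|}\Big(\prod_v\nu_v\mu_v+o(1)\Big) \]
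to \eqref{unfold}, and atypical curves affect only the error term.

As $T\to\infty$, the mass of these bundles tends to $M$, uniformly in $d$. By Proposition \ref{cusp}, the contribution of the other bundles, divided by $q^{10d}$, tends to $0$ uniformly in $d$. Using \eqref{siegel} we obtain
\[ N_n(d)=(n\,c_\Sigma+o(1))\,q^{10d}, \]
and the atypical curves contribute $o(q^{10d})$ to $N_n(d)$.

The weight $1/(|\Aut E|\,|E(K)[n]|)$ equals $1/2$ for typical curves, and is always at least $1/(24n^2)$. Hence
\[ \sum_{E\in\Sigma(d)}s_n(E)\sim2n\,c_\Sigma\,q^{10d}, \]
with the atypical curves again negligible.

The case $n=1$ is the asymptotic for $|\Sigma(d)|$. So $s_n$ has average $n$, and $|\Sel_n|$ has average $n+1$ for $n=2,3,5$. Also $|\Sel_4(E)|\le s_4(E)+|\Sel_2(E)|$, with equality when $E$ is typical. Thus $|\Sel_4|$ has average $4+3=7$. \qed

\subsection{Proof of Theorem \ref{ranks}}
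Both deductions follow the pattern of \cite{BS3,BS5}.

(1) If $E$ has rank $r$, then $20r-15\le5^r\le|\Sel_5(E)|$, and the right side has average $6$. This gives the bound $21/20$. If a proportion $x$ of the curves have rank at least $2$, then $25x+(1-x)\le6+o(1)$. Hence $x\le5/24+o(1)$.

(2) Choose a place $v_0$ of odd degree. Let $\Sigma$ be the large family of curves which have multiplicative reduction with $v_0(\Delta_{\min})=2$ at $v_0$, and $v(\Delta_{\min})\le1$ at all other places. By Theorem \ref{main} it has positive density among all curves.

A curve in $\Sigma(d)$ has conductor of degree $12d-\deg v_0$. Its $L$-function is a polynomial $L(E,T)$ of degree $12d-\deg v_0+4\gamma-4$, which is odd. Twisting by the quadratic extension of the constant field is an involution of $\Sigma(d)$ that replaces $L(E,T)$ by $L(E,-T)$. As the degree is odd, it reverses the sign of the functional equation. So each sign occurs for exactly half of $\Sigma(d)$.

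Choose $\ell\in\{3,5\}$ different from $p$. By the parity theorem of Trihan and Yasuda \cite{TY}, the sign equals $(-1)^r$, where $r$ is the corank of the $\ell^\infty$-Selmer group. For typical $E$, the Cassels--Tate pairing gives $\dim_{\bF_\ell}\Sel_\ell(E)\equiv r\pmod2$. Let $x$ be the proportion of $\Sigma(d)$ with $\Sel_\ell(E)=0$. Theorem \ref{main} gives
\[ x+\ell^2\Big(\frac12-x\Big)+\frac\ell2\le\ell+1+o(1), \]
and so $x\ge\frac{\ell-2}{2(\ell-1)}-o(1)\geq\frac14-o(1)$.

These curves have rank $0$, and their Tate--Shafarevich groups have trivial $\ell$-part. Over a global function field, finiteness of the $\ell$-part for one prime $\ell$ implies finiteness of the whole group and the Birch and Swinnerton-Dyer conjecture \cite{KT}. \qed

\end{document}
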